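# Exponentially accurate quasi-particle dynamics of slow kinks in nonlinear wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the slow collision of any number of mutually repelling kinks in a scalar field theory with an analytic potential. Neither integrability nor symmetry is assumed. We prove that the field stays close to a linear superposition of kinks whose centers follow a chain of Toda type. For speeds of order $\varepsilon$, the non-particle part of the outgoing field is at most $\exp[-(\omega_*\tau_*-o(1))/\varepsilon]$ for an exponentially long time. Here $\omega_*$ is the lowest vibration frequency of the kinks, and $\tau_*$ is the distance from the real time axis to the nearest singularity of the particle trajectories. For two kinks of speed $v$ in the $\phi^6$ model, the bound is $\exp[-(\pi/2-o(1))/v]$ and holds for all later times. The best bound previously known for that model was $O(v^k)$ for every $k$.

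## 1. Introduction

A localized wave deserves to be called a particle if it survives its encounters with other such waves. In an integrable equation it survives them exactly. In other equations a collision is expected to leave behind radiation and excited internal modes. We call this residue the *defect* of the collision. Its size sets the ultimate accuracy of any description of the field by finitely many particles.

The particle view of kinks goes back to Perring & Skyrme [1]. The exponential force between distant kinks is classical [2], as is the formal reduction of soliton trains to chains of particles [3]. Christov & Christov [4] described two sine-Gordon solitons by a linear superposition of undeformed shapes with unknown centers. They derived a pseudo-Newtonian law for these *quasi-particles* and tested it numerically against the exact solution. They also proposed that the description extends to non-integrable equations and to $N$ waves, and that it can be refined by successive approximations. Collective-coordinate models have since been improved considerably [5], though without error bounds.

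Rigorous results are more recent. Chen & Jendrej [6] constructed pure multi-kinks in one direction of time. Jendrej, Kowalczyk & Lawrie [7] and Jendrej & Lawrie [8] justified the particle law for attracting kinks that separate with vanishing speeds. These works do not pass through a collision. For nearly equal solitons of the quartic Korteweg–de Vries equation, Martel & Merle [9] did so and found a defect of power size. The result closest to ours is that of Moutinho [10,11], who proved that the defect of the symmetric two-kink collision in the $\phi^6$ model is $O(v^k)$ for every $k$.

In this Letter we treat $N$ kinks, of possibly different masses, in an arbitrary analytic potential, and we obtain an exponential bound with an explicit rate. For two kinks with velocities $v_1>v_2$, separated by a vacuum of mass $m$, it reads

$$
\text{defect}\le \exp\Big[-\frac{\pi\omega_*/m-o(1)}{v_1-v_2}\Big].\tag{1}
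$$

The precise statements are in Section 4.

An exponent of the form "frequency times distance to a complex singularity" is familiar from adiabatic invariants [12] and from the radiation of small breathers [13]. Exponential bounds for slow–fast systems go back to Neishtadt [14]; see [15] for slow manifolds of evolution equations. Instead of iterating normal forms, we remove the temporal frequencies above the spectral gap, in coordinates that move with the kinks. The resulting problem can be solved in a whole strip of complex time, and analyticity then shows that the removed part is exponentially small.

## 2. The field equation and its kink solutions

We consider

$$
u_{tt}-u_{xx}+W'(u)=0,\tag{2}
$$

where $W\ge0$ is real-analytic on $\mathbb R$. Let $a_0<\dots<a_N$, $N\ge2$, be consecutive zeros of $W$ with $W''(a_j)=m_j^2$, $m_j>0$. Let $m_{\min}$ and $m_{\max}$ be the extreme values of $m_j$, and put $\theta=m_{\min}/(2m_{\max})$. Finite-energy solutions are global and conserve

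$$
E=\int\big(\tfrac12u_t^2+\tfrac12u_x^2+W(u)\big)dx,\qquad P=-\int u_tu_x\,dx.\tag{3}
$$

We measure differences of fields by $\|\zeta\|_e^2=\|\zeta\|_{H^1}^2+\|\zeta_t\|_{L^2}^2$.

Fix a kink $H_j$ that rises from $a_{j-1}$ to $a_j$. It satisfies $H_j'=\sqrt{2W(H_j)}$ and has mass $M_j=\int H_j'^2$. The right-hand side of this equation continues analytically through both vacua, with simple zeros, and so can be linearized analytically there. Hence $H_j$ is holomorphic in a thin strip about $\mathbb R$ and in two half-planes $|\operatorname{Re}z|>z_0$, where

$$
\begin{aligned}
H_j(z)&=a_{j-1}+A_j^-e^{m_{j-1}z}+O(e^{2m_{j-1}z}),&&\operatorname{Re}z<-z_0,\\
H_j(z)&=a_j-A_j^+e^{-m_jz}+O(e^{-2m_jz}),&&\operatorname{Re}z>z_0.
\end{aligned}\tag{4}
$$

Here $A_j^\pm>0$, and the expansions may be differentiated.

The operator $L_j=-\partial_z^2+W''(H_j)$ is nonnegative, and zero is a simple isolated eigenvalue with eigenfunction $H_j'$. Let $\omega_j^2$ be the bottom of the rest of its spectrum, which is either an internal mode or the edge of the continuum. We set $\omega_*=\min_j\omega_j>0$.

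With $\gamma(v)=(1-v^2)^{-1/2}$, a train of free kinks is

$$
K=a_0+\sum_{j=1}^N\big[H_j\big(\gamma(v_j)(x-v_jt-x_j)\big)-a_{j-1}\big].\tag{5}
$$

Fix real numbers $\nu_1>\dots>\nu_N$ and $c_1,\dots,c_N$. The incoming train $K^-$ has the parameters

$$
v_j^-=\varepsilon\nu_j,\qquad x_j^-=x_j^\varepsilon+c_j,\qquad x_1^\varepsilon=0,\qquad x_{j+1}^\varepsilon-x_j^\varepsilon=\frac2{m_j}\ln\frac1\varepsilon.\tag{6}
$$

For $N=2$ any incoming positions can be brought to this form by translating $x$ and $t$. For $N\ge3$ this is the regime in which all the kinks collide together. We study the solution $u$ for which $\|u-K^-\|_e\to0$ exponentially as $t\to-\infty$. Its existence and uniqueness [6] will be recovered below.

In the slow time $s=\varepsilon t$, the relevant particle system is

$$
M_jq_j''=F_j(q):=f_{j-1}-f_j,\qquad f_j=2m_j^2A_j^+A_{j+1}^-e^{-m_j(q_{j+1}-q_j)},\tag{7}
$$

with $f_0=f_N=0$ and $q_j=\nu_js+c_j+o(1)$ as $s\to-\infty$. Integrating twice from $-\infty$ gives a contraction on a half-plane $\operatorname{Re}s<-S$, so $q$ exists and is holomorphic there. Conservation of energy extends $q$ to all real $s$, with bounded velocities and with gaps bounded below.

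These particles scatter, as in Moser's analysis of the Toda chain [16]. Since $\sum_{k\le j}M_kq_k''=-f_j$, each $f_j$ is integrable. The velocities therefore have limits $\nu_1^+\le\dots\le\nu_N^+$.

Suppose that $\nu_j^+=\dots=\nu_k^+$ is a maximal block with $k>j$. Then $f_{j-1}$ and $f_k$ decay exponentially, so $(q_k-q_j)''\ge-Ce^{-cs}$. As $(q_k-q_j)'\to0$, the difference $q_k-q_j$ is bounded above. This contradicts the integrability of $f_j$. Consequently

$$
q_j=\nu_j^+s+c_j^++O(e^{-cs}),\qquad \nu_1^+<\dots<\nu_N^+,\tag{8}
$$

and the same contraction extends $q$, together with (8), to a half-plane $\operatorname{Re}s>S$. Thus $q$ is holomorphic in some strip $|\operatorname{Im}s|<\tau$. We define $\tau_*>0$ as the supremum of such $\tau$.

## 3. From the continuous field to discrete trajectories

Fix $0<\kappa<\omega_*\tau_*$ and $0<\beta<\theta/4$. Choose $\tau<\tau_*$ and $0<\omega_0<\omega_1<\omega_*$ with $\kappa_0:=\omega_0\tau>\kappa$. Throughout, $\varepsilon$ is small, constants do not depend on it, and $o(1)$ refers to $\varepsilon\to0$.

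### 3.1. Superposition along unknown trajectories

Let $s$ range over the strip $|\operatorname{Im}s|<\tau$, and write $\sigma=|\operatorname{Re}s|$. In this strip $q'$ and $\operatorname{Im}q$ are bounded. We can fix $\mu\in(0,\pi/4\tau)$ such that $m_j\operatorname{Re}(q_{j+1}-q_j)\ge4\mu\sigma-C$. Note that $|\cosh\mu s|$ is comparable to $e^{\mu\sigma}$.

Let $\mathcal H$ denote the Hardy space of the strip, with values in a Hilbert space. Its norm is the supremum of the $L^2$ norms along horizontal lines. For a function of $s$ alone we put $\|\alpha\|_*=\|\cosh(\mu s)\alpha\|_{\mathcal H}$.

*Trajectories.* Given a $\mathbb C^N$-valued $\alpha$ with $\|\alpha\|_*<\delta:=\varepsilon^{\theta-2\beta}$, define

$$
\xi(s)=\int_0^\infty s'\alpha(s-s')\,ds',\qquad X_j=x_j^\varepsilon+q_j+\xi_j.\tag{9}
$$

Then $\xi''=\alpha$, $|\xi'|\lesssim\delta$ and $|\xi|\lesssim\delta(1+\sigma)$. As $\operatorname{Re}s\to+\infty$, $X_j'$ tends to $\tilde\nu_j=\nu_j^++\int_{\mathbb R}\alpha_j$. We interpolate between the limiting Lorentz factors by setting

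$$
V_j=\nu_j+\tfrac12(\tilde\nu_j-\nu_j)(1+\tanh\mu s),\qquad\gamma_j=\gamma(\varepsilon V_j).\tag{10}
$$

Using Young's inequality for the term $\xi'$, we have

$$
\|X''\|_*+\|X'-V\|_*\lesssim1,\qquad|\gamma_j'|+|\gamma_j''|\lesssim\varepsilon^2e^{-2\mu\sigma}.\tag{11}
$$

Put $\ell=\ln(1/\varepsilon)/(2m_{\max})$, so that $e^{m_{\max}\ell}=\varepsilon^{-1/2}$ and $e^{-m_{\min}\ell}=\varepsilon^\theta$. The distances $r_j=X_{j+1}-X_j$ obey

$$
m_j\operatorname{Re}r_j\ge2\ln\tfrac1\varepsilon+3\mu\sigma-C,\qquad|r_j|\lesssim\ell+\sigma,\qquad|\operatorname{Im}r_j|\lesssim1+\delta\sigma.\tag{12}
$$

In particular, $\operatorname{Re}r_j\ge4\ell-C$.

*Moving coordinates.* On a real $y$-axis take the *cores* $I_j=[y_j-\ell,y_j+\ell]$, with $y_j=j(2\ell+1)$. They are separated by gaps of unit length. Let $x=\Phi(s,y)$ be continuous in $y$, equal to $X_j(s)+y-y_j$ on $I_j$, affine on the gaps, and of slope one on the two outer half-lines.

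The Jacobian $J=\Phi_y$ equals $r_j-2\ell$ on the $j$th gap and $1$ elsewhere. By (12), $|J|\ge1$ and $\arg J=o(1)$ uniformly. The velocity $B=\Phi_s$ is bounded. On each piece we define

$$
\partial_x=J^{-1}\partial_y,\qquad\partial_t=\varepsilon(\partial_s-B\partial_x).\tag{13}
$$

For real $s$ and real trajectories these are the ordinary derivatives. Let $\|\cdot\|_J$ be the norm of $L^2(|J|dy)$ at fixed $s$, and let $\langle g,\tilde g\rangle=\int g\tilde g\,J\,dy$. For a function of $(s,y)$ we put

$$
Ug=\cosh(\mu s)J^{1/2}g,\qquad\|g\|_*=\|Ug\|_{\mathcal H(L^2(dy))}.\tag{14}
$$

*The superposition.* The coordinate $z_j=\Phi-X_j$ is real on $I_j$. Elsewhere $|\operatorname{Re}z_j|\ge\ell$ and $\operatorname{Im}z_j=o(1)\operatorname{Re}z_j$. Therefore $Q_j=H_j(\gamma_jz_j)$ is holomorphic in $s$, however large $\operatorname{Im}X_j$ may be. We define

$$
Q=a_0+\sum_j(Q_j-a_{j-1}),\qquad\mathcal E=Q_{tt}-Q_{xx}+W'(Q).\tag{15}
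$$

Let $\varphi_j$ equal $H_j'(y-y_j)$ on $I_j$ and zero elsewhere. We claim that

$$
\|\mathcal E\|_*\lesssim\varepsilon^2\ell^{1/2},\qquad\big\|\varepsilon^{-2}\langle\mathcal E,\varphi_j\rangle+M_jX_j''-F_j(q+\xi)\big\|_*\lesssim\varepsilon^\theta.\tag{16}
$$

To prove this, write $\mathcal E=\sum_j\mathcal E_j+R$, where $\mathcal E_j$ is the residual of $Q_j$ alone and $R=W'(Q)-\sum_jW'(Q_j)$. Differentiating, and using $1-\gamma_j^2=-\varepsilon^2\gamma_j^2V_j^2$, we find

$$
\mathcal E_j=-\varepsilon^2\gamma_jX_j''H_j'(\gamma_jz_j)+\varepsilon^2\gamma_j^2(X_j'^2-V_j^2)H_j''(\gamma_jz_j)+O\big(\varepsilon^4e^{-2\mu\sigma-m_{\min}|z_j|/2}\big).\tag{17}
$$

By (11), $\|\mathcal E_j\|_*\lesssim\varepsilon^2$. Over $[-\ell,\ell]$ we have $\int H_j'^2=M_j+O(\varepsilon^\theta)$ and $\int H_j'H_j''=O(\varepsilon^\theta)$. On the other cores, $\mathcal E_j$ carries an extra factor $O(\varepsilon^\theta)$. Thus $\sum_k\mathcal E_k$ contributes $-\varepsilon^2M_jX_j''$ to $\langle\mathcal E,\varphi_j\rangle$, with an admissible error.

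Next consider $R$ between $y_j$ and $y_{j+1}$. There $Q=a_j+\sum_k\psi_k$, with the tails $\psi_k=Q_k-a_k$ for $k\le j$ and $\psi_k=Q_k-a_{k-1}$ for $k>j$. Since $W'(a_k)=0$, Eqs. (4) and (12) give

$$
|R|\lesssim|\psi_j\psi_{j+1}|+\sum_{k\ne j,j+1}|\psi_k|\lesssim\varepsilon^2e^{-2\mu\sigma}.
$$

For $y<y_1$ and $y>y_N$ the same bound holds with additional exponential decay in $y$. The first estimate in (16) follows.

On $I_j$, the tails of the two neighbors are $O(\varepsilon^{3/2}e^{-2\mu\sigma})$, and all other tails are $O(\varepsilon^{2+\theta}e^{-2\mu\sigma})$. With $z=z_j$, Taylor expansion gives

$$
\begin{aligned}
R={}&[W''(H_j)-m_j^2]A_{j+1}^-e^{m_j(z-r_j)}\\&-[W''(H_j)-m_{j-1}^2]A_{j-1}^+e^{-m_{j-1}(z+r_{j-1})}+O(\varepsilon^{2+\theta}e^{-2\mu\sigma}),
\end{aligned}\tag{18}
$$

where the term of a missing neighbor is omitted. Because $H_j'''=W''(H_j)H_j'$,

$$
\int_{-\ell}^\ell[W''(H_j)-m_j^2]e^{m_jz}H_j'\,dz=\big[(H_j''-m_jH_j')e^{m_jz}\big]_{-\ell}^{\ell}=-2m_j^2A_j^++O(\varepsilon^\theta).
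$$

The corresponding integral for the left neighbor is $-2m_{j-1}^2A_j^-+O(\varepsilon^\theta)$. In view of (6), $\langle R,\varphi_j\rangle=\varepsilon^2F_j(q+\xi)+O(\varepsilon^{2+\theta}e^{-2\mu\sigma})$. This completes the proof of (16).

### 3.2. Deformation of the profile

We now seek a correction $w$ to $Q$. Let $L=-\partial_x^2+W''(Q)$.

*The spectral gap.* For each $s$ in the strip and each $w\in H^1(dy)$,

$$
\operatorname{Re}\int\big(J^{-1}|w_y|^2+JW''(Q)|w|^2\big)dy\ge(\omega_*^2-o(1))\|w\|_J^2-C\sum_j|\langle w,\varphi_j\rangle|^2.\tag{19}
$$

Indeed, since $\arg J=o(1)$, we may replace $J$ by $|J|$ at the cost of a factor $1-o(1)$ on the first term and an error $o(1)\|w\|_J^2$. In the real variable $\tilde x=\int|J|dy$, the cores have centers $\tilde x_j$ and are at least $\ell$ apart.

Take cutoffs with $\sum\chi_j^2=1$, $\chi_j=1$ on $I_j$ and $|\partial_{\tilde x}\chi_j|\lesssim1/\ell$. On the support of $\chi_j$ we have $W''(Q)=W''(H_j(\tilde x-\tilde x_j))+o(1)$. Also $\int\chi_jwH_j'\,d\tilde x=\langle w,\varphi_j\rangle+o(1)\|w\|_J$. Applying $L_j\ge\omega_*^2$ to the component of $\chi_jw$ orthogonal to $H_j'$, and summing over $j$, gives (19). As $W''(Q)$ is bounded, the first term on the right of (19) may also be replaced by $c(\|w\|_J^2+\|w_x\|_J^2)$.

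By the Lax–Milgram theorem, for each $g\in L^2$ there are unique $w\in H^1$ and $\lambda\in\mathbb C^N$ with

$$
Lw=g+\sum_j\lambda_j\varphi_j,\qquad\langle w,\varphi_j\rangle=0\quad(1\le j\le N).\tag{20}
$$

Both $w$ and $w_x$ are continuous in $y$, and the solution depends holomorphically on $s$, $\alpha$ and $g$. Moreover,

$$
\|w\|_J\le\omega_1^{-2}\|g\|_J,\qquad\|w_x\|_J+\|w_{xx}\|_J\lesssim\|g\|_J,\qquad|\langle Lw,\varphi_j\rangle|\lesssim\varepsilon^\theta\|g\|_J.\tag{21}
$$

The bounds on $w$ and $w_x$ come from (19). Testing (20) with a fixed bump function centered at $y_j$ bounds $\lambda_j$, and hence $w_{xx}$. For the last bound, integrate by parts twice on $I_j$ and use $L_jH_j'=0$. The boundary terms carry the factor $\varepsilon^\theta$, and $W''(Q)-W''(H_j)=O(\varepsilon^{3/2})$ on $I_j$.

*Removal of the high frequencies.* Let $\Pi$ be the Fourier projection in $s$ onto the frequencies $|k|\le\omega_0/\varepsilon$. It commutes with complex translations of $s$. Plancherel's theorem and the Cauchy–Schwarz inequality give, for $\mathsf g\in\mathcal H$,

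$$
\|\varepsilon\partial_s\Pi\mathsf g\|_{\mathcal H}\le\omega_0\|\mathsf g\|_{\mathcal H},\qquad\sup_{|\operatorname{Im}s|<\tau}\|\Pi\mathsf g(s)\|\lesssim\varepsilon^{-1/2}\|\mathsf g\|_{\mathcal H}.\tag{22}
$$

The Fourier transform of $\mathsf g$, multiplied by $e^{\tau|k|}$, is square-integrable. Hence

$$
\sup_{s\in\mathbb R}\|(\varepsilon\partial_s)^i(1-\Pi)\mathsf g(s)\|\lesssim e^{-\kappa_0/\varepsilon}\|\mathsf g\|_{\mathcal H},\qquad i=0,1,2.\tag{23}
$$

Put $Z_0=U^{-1}\varepsilon\partial_s\Pi U$ and $Z_1=U^{-1}\varepsilon\partial_s(1-\Pi)U$. Let $p=\mu\tanh\mu s+J_s/(2J)$, which is bounded. By (13), $\partial_t=D+Z_1$, where $D$ is the first of the two truncated derivatives

$$
Dw=Z_0w-\varepsilon(Bw_x+pw),\qquad D_2w=Z_0Dw-\varepsilon\big(B\,D(w_x)+p\,Dw\big).\tag{24}
$$

For the solution $w$ of (20), Eqs. (21) and (22) yield $\|Dw\|_*+\|D(w_x)\|_*\lesssim\|g\|_*$ and

$$
\|D_2w\|_*\le\big(\omega_0^2/\omega_1^2+C\varepsilon\big)\|g\|_*,\qquad\|\langle D_2w,\varphi_j\rangle\|_*\lesssim\varepsilon\|g\|_*.\tag{25}
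$$

The second bound holds because $J=1$ on $I_j$. Thus $Z_0$ commutes with pairing against $\varphi_j$, and $\langle Z_0w,\varphi_j\rangle=0$.

Write $W'(Q+w)=W'(Q)+W''(Q)w+wG(w)$. The function $G$ is holomorphic for small $w$, and $G(0)=0$. Since $|J|\lesssim\ell|\cosh\mu s|^2$, the norm of $w$ in $\mathcal H(H^1(dy))$ is $O(\ell^{1/2}\|g\|_*)$. If $\|g\|_*<\varepsilon^{2-\beta}$, then (22) gives $|\Pi w|\le\varepsilon$ everywhere. Therefore

$$
\|wG(\Pi w)\|_*\lesssim\varepsilon\|g\|_*.\tag{26}
$$

*Solution of the truncated equation.* We will solve

$$
Lw+\mathcal N=0,\qquad\mathcal N:=\mathcal E+D_2w+wG(\Pi w).\tag{27}
$$

The unknowns are $\cosh(\mu s)\alpha$ and $Ug$. They range over fixed Hardy spaces, in the balls of radii $\delta$ and $\varepsilon^{2-\beta}$. Given them, form $X$ by (9) and $w$ by (20), and set

$$
\rho_j=\varepsilon^{-2}\langle Lw+\mathcal N,\varphi_j\rangle+M_jX_j''-F_j(q+\xi).
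$$

By (16), (21), (25) and (26), $\|\rho\|_*\lesssim\varepsilon^{\theta-\beta}=o(\delta)$.

The new value of $Ug$ is defined to be $-U\mathcal N$. By (16), (25) and (26), its norm is at most $(\omega_0^2/\omega_1^2+o(1))\varepsilon^{2-\beta}$. The new value $\tilde\alpha$ of $\alpha$ is the solution of

$$
M\tilde\alpha-F'(q)\tilde\xi=F(q+\xi)-F(q)-F'(q)\xi+\rho,\tag{28}
$$

where $M=\operatorname{diag}(M_j)$ and $\tilde\xi$ is formed from $\tilde\alpha$ as in (9).

This is a Volterra equation with $|F'(q)|\lesssim e^{-4\mu\sigma}$, and Picard iteration solves it in holomorphic functions. Gronwall's inequality for $|\tilde\xi|/(1+\sigma)$, along each horizontal line, bounds $\|\tilde\alpha\|_*$ by a constant times the norm of the right-hand side. The Taylor remainder there is $O(\delta^2(1+\sigma)^2e^{-3\mu\sigma})$. Hence $\|\tilde\alpha\|_*=o(\delta)$.

The map just defined is bounded and is built from holomorphic operations, so it is holomorphic. We apply the Earle–Hamilton theorem [17]: a holomorphic self-map of a bounded domain in a complex Banach space has exactly one fixed point if its image stays at a positive distance from the complement.

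At the fixed point, (28) says that $\langle Lw+\mathcal N,\varphi_j\rangle=0$, while $g=-\mathcal N$ says that $Lw+\mathcal N=\sum\lambda_j\varphi_j$. Thus $\lambda=0$, and (27) holds. The map commutes with Schwarz reflection in the real $s$-axis. By uniqueness, $X$ and $w$ are real for real $s$.

*The residual in real time.* From now on $s$ is real, $\sigma=\varepsilon|t|$, and $u_a=Q+w$. Cauchy's estimates give

$$
\|w\|_e\lesssim\varepsilon^{2-\beta}e^{-\mu\sigma},\qquad|X''|+|X'-V|\lesssim e^{-\mu\sigma}.\tag{29}
$$

The functions $w$, $w_x$ and $w_t$ are continuous across the ends of the cores, so the second derivatives of $u_a$ have no singular part. By (27), the residual of $u_a$ in (2) is

$$
\mathcal R=(w_{tt}-D_2w)+w\,[G(w)-G(\Pi w)].
$$

Since $Z_0Z_1=0$, Eq. (24) gives

$$
w_{tt}-D_2w=Z_1Dw+Z_1^2w-\varepsilon(BZ_1w_x+pZ_1w).
$$

Every term of $\mathcal R$ thus contains $1-\Pi$ acting on a bounded element of a Hardy space. By (23),

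$$
\|\mathcal R(t)\|_{L^2}\lesssim e^{-\kappa_0/\varepsilon}e^{-\mu\varepsilon|t|},\qquad t\in\mathbb R.\tag{30}
$$

### 3.3. Return to the exact equation

It remains to show that the dynamics do not amplify (30) by more than $e^{o(1/\varepsilon)}$ times a power of $t$. We use an energy corrected by a localized momentum, a standard device for multi-solitons (see, e.g., [11,18]).

Put $b_j=\varepsilon V_j$ and $Y_j=H_j'(\gamma_jz_j)$. Let $\mathcal M(t)$ be the union of the middle thirds of the intervals $[X_j,X_{j+1}]$. Let $b(t,x)$ be continuous, affine on each middle third, and equal to $b_j$ on the component of $\mathbb R\setminus\mathcal M$ that contains $X_j$. Define

$$
\mathcal L=-\partial_x(1-b^2)\partial_x+W''(Q),\qquad n=\varepsilon^\theta e^{-\theta\mu\sigma},\qquad d=n^{1/3}+\frac{\varepsilon}{1+\sigma}.
$$

By (12), $e^{-m_{\min}r_j/4}\lesssim n$. We also have $(1-b_j^2)\partial_x^2Y_j=W''(Q_j)Y_j$. Together with (4) and (29), these facts give

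$$
\begin{gathered}
\|\mathcal LY_j\|_{H^{-1}}+\|Y_j\|_{H^1(\mathcal M)}+\|(\partial_t+b\partial_x+b_x)Y_j\|_{L^2}\lesssim n,\\
\|(\partial_t+b\partial_x)Q\|_\infty+\|w\|_\infty\lesssim n,\qquad|b_t|+|b_x|\lesssim n+d\,\mathbf 1_{\mathcal M}.
\end{gathered}\tag{31}
$$

Let $\zeta$ solve the linearized equation $\zeta_{tt}-\zeta_{xx}+W''(u_a)\zeta=0$. Put $\zeta_b=\zeta_t+b\zeta_x$ and $\Gamma_j=\langle\zeta,Y_j\rangle$, and let $\zeta^\perp$ be the part of $\zeta$ orthogonal to all the $Y_j$. Consider

$$
\mathcal F=\tfrac12\|\zeta_b\|_{L^2}^2+\tfrac12\langle\mathcal L\zeta,\zeta\rangle,\qquad\mathcal G=\mathcal F+d^2|\Gamma|^2.
$$

Since $\|Y_j-\varphi_j\|_{L^2}=o(1)$, Eq. (19) shows that $\mathcal L$ is coercive in $H^1$ on $\zeta^\perp$. By (31), the other terms in $\langle\mathcal L\zeta,\zeta\rangle$ are $O(n|\Gamma|^2+n|\Gamma|\,\|\zeta^\perp\|_{H^1})$. Because $n\le d^3$,

$$
\mathcal G\asymp\|\zeta_b\|_{L^2}^2+\|\zeta^\perp\|_{H^1}^2+d^2|\Gamma|^2,\qquad d^2\|\zeta\|_e^2\lesssim\mathcal G\lesssim\|\zeta\|_e^2.\tag{32}
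$$

Furthermore, $\int_{\mathcal M}(\zeta_t^2+\zeta_x^2+\zeta^2)\lesssim\mathcal G$, with no loss of a factor $d^2$, since the $Y_j$ are $O(n)$ on $\mathcal M$.

Integration by parts gives

$$
\begin{aligned}
\frac{d\mathcal F}{dt}={}&\int[W''(Q)-W''(u_a)]\zeta\zeta_b+\frac12\int\zeta^2(\partial_t+b\partial_x)W''(Q)\\
&+\int b_t\zeta_t\zeta_x-\frac12\int b_x\big(\zeta_t^2+\zeta_x^2-W''(Q)\zeta^2\big),\\
\frac{d\Gamma_j}{dt}={}&\langle\zeta_b,Y_j\rangle+\langle\zeta,(\partial_t+b\partial_x+b_x)Y_j\rangle.
\end{aligned}
$$

By (31) and (32), $|\dot{\mathcal F}|\lesssim(n/d^2+d)\mathcal G\lesssim d\,\mathcal G$ and $|\dot\Gamma|\lesssim\mathcal G^{1/2}$. Hence $|\dot{\mathcal G}|\lesssim(d+|\dot d|/d)\mathcal G$.

Now $\int n^{1/3}dt\lesssim\varepsilon^{\theta/3-1}$. The remaining part of $d$ has a logarithmic integral, and so does $|\dot d|/d$, because $d$ is monotone on each half-line. We conclude that, for all $t$ and $t'$,

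$$
\|\zeta(t)\|_e\le e^{C\varepsilon^{\theta/3-1}}(1+|t|)^{C_0}(1+|t'|)^{C_0}\|\zeta(t')\|_e,\tag{33}
$$

with $C_0$ independent of $\varepsilon$.

Finally, write $u=u_a+\zeta$. Then $\zeta$ solves the linearized equation with the source $-\mathcal R+O(\zeta^2)$. We solve Duhamel's equation from $t=-\infty$ up to $T=e^{\eta/\varepsilon}$, in the norm

$$
\|\zeta\|_T=\sup_{t\le T}e^{\mu\varepsilon\max(-t,0)/2}\|\zeta(t)\|_e.
$$

By (30) and (33), the forcing term has norm at most $e^{o(1/\varepsilon)}T^{C_0}e^{-\kappa_0/\varepsilon}$. On a ball of small radius $\varrho$, the nonlinear term has Lipschitz constant at most $e^{o(1/\varepsilon)}T^{2C_0+1}\varrho$.

Take $\kappa_1\in(\kappa,\kappa_0)$, and choose $\eta>0$ with $C_0\eta<\kappa_0-\kappa_1$ and $(2C_0+1)\eta<\kappa_1$. The Duhamel map is then a contraction on the ball of radius $e^{-\kappa_1/\varepsilon}$. Thus

$$
\|u(t)-u_a(t)\|_e\le e^{-\kappa_1/\varepsilon}\qquad\text{for all }t\le e^{\eta/\varepsilon}.\tag{34}
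$$

By construction, $u-K^-$ decays exponentially as $t\to-\infty$. The growth in (33) is only polynomial, so any other solution with this property satisfies the same Duhamel equation. That equation is a contraction near $t=-\infty$ in any sufficiently weak exponential weight, and the two solutions coincide.

## 4. Analytical results

### 4.1. Dynamics of the quasi-particles

Replacing each $\gamma_j$ by $1$ changes $Q$ by $O(\varepsilon^2)$ in the norm $\|\cdot\|_e$. Equations (9), (29) and (34) therefore prove the following.

**Theorem 1.** *Let $W$, $\nu_j$, $c_j$ and $u$ be as in Section 2, and let $0<\beta<\theta/4$. There are $C,\eta>0$ such that, for all small $\varepsilon$, there exist real trajectories $X_j$ with*

$$
\Big\|u-a_0-\sum_j\big[H_j(x-X_j(\varepsilon t))-a_{j-1}\big]\Big\|_e\le C\varepsilon^{2-\beta},
$$

$$
|X_j(\varepsilon t)-x_j^\varepsilon-q_j(\varepsilon t)|\le C\varepsilon^{\theta-2\beta}(1+\varepsilon|t|)
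$$

*for all $t\le e^{\eta/\varepsilon}$.*

This justifies the superposition of undeformed shapes proposed in [4], through the whole collision and for non-integrable equations. The cross-mass of [4] is $8r/\sinh r$ at separation $r$. It is $O(\varepsilon^2\ln(1/\varepsilon))$ in this regime, and so does not appear in the leading-order law (7).

The trajectories also determine $\tau_*$. For two kinks, the center of mass moves uniformly, and (7) gives

$$
q_2-q_1=\frac2{m_1}\ln\cosh\frac{m_1(\nu_1-\nu_2)(s-s_0)}2+\text{const}.
$$

Hence

$$
\tau_*=\frac{\pi}{m_1(\nu_1-\nu_2)}\qquad(N=2).\tag{35}
$$

If $W$ is periodic with one zero per period, then all $m_j=m$, all $M_j$ are equal, and (7) is the Toda chain. Let $\mathsf L$ be the symmetric tridiagonal matrix with diagonal entries $mq_j'(0)$ and off-diagonal entries $(mf_j(0)/M_1)^{1/2}$. Its eigenvalues are $m\nu_j$, and $\nu_j^+=\nu_{N+1-j}$. The classical solution [16,19] is

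$$
mq_j(s)=mq_j(0)-\ln\big[\Delta_j(s)/\Delta_{j-1}(s)\big],
$$

where $\Delta_j$ is the leading $j\times j$ minor of $e^{-s\mathsf L}$ and $\Delta_0=1$.

When $m(\nu_1-\nu_N)|\operatorname{Im}s|<\pi$, the eigenvalues of the normal matrix $e^{-s\mathsf L}$ lie in an open half-plane bounded by a line through the origin. A scalar multiple of this matrix then has a positive definite Hermitian part, so no principal minor vanishes. Consequently, for all offsets $c_j$,

$$
\tau_*\ge\frac{\pi}{m(\nu_1-\nu_N)}.\tag{36}
$$

### 4.2. Dynamics of the kinks

As $s\to+\infty$, Eq. (9) gives $X_j=\tilde\nu_js+x_j^++O(e^{-\mu s})$, where $x_j^+=x_j^\varepsilon+c_j^+-\int_{\mathbb R}s\alpha_j\,ds$. Let $K^+$ be the free train (5) with positions $x_j^+$ and velocities $v_j^+=\varepsilon\tilde\nu_j$. By (10) and (29), $\|u_a-K^+\|_e\lesssim e^{-\mu\varepsilon t}$ for $t\ge0$.

At $t=C\varepsilon^{-2}$, with $C$ large, this difference and the overlaps of the kinks are below $e^{-\kappa_1/\varepsilon}$. Combining this with (34) and the conservation of (3), we obtain the main result.

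**Theorem 2.** *Let $W$, $\nu_j$, $c_j$ and $u$ be as in Section 2, let $0<\kappa<\omega_*\tau_*$, and let $0<\beta<\theta/4$. There are $C,\eta>0$ such that, for all small $\varepsilon$, there is a free train $K^+$ with*

$$
v_j^+=\varepsilon\big(\nu_j^++O(\varepsilon^{\theta-2\beta})\big),\qquad x_j^+=x_j^\varepsilon+c_j^++O(\varepsilon^{\theta-2\beta}),
$$

*for which*

$$
\|u(t)-K^+(t)\|_e\le e^{-\kappa/\varepsilon}\qquad\text{when }C\varepsilon^{-2}\le t\le e^{\eta/\varepsilon}.\tag{37}
$$

*The incoming and outgoing values of $\sum M_j\gamma(v_j)$, and those of $\sum M_j\gamma(v_j)v_j$, differ by at most $e^{-\kappa/\varepsilon}$.*

With (35), this is the bound (1). With (36), it gives the same bound for any number of kinks in a periodic potential, with $v_1-v_N$ in place of $v_1-v_2$.

For two kinks, $E^2-P^2$ determines the absolute value of the relative rapidity, and $P$ then determines both velocities. The outgoing velocities therefore agree with those of a relativistic elastic collision up to $O(\varepsilon^{-1}e^{-\kappa/\varepsilon})$. Since $\kappa<\omega_*\tau_*$ is arbitrary, the factor $\varepsilon^{-1}$ is immaterial.

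In a symmetric collision the upper limit on $t$ can be removed. Let $W$ be even, $N=2$, $a_1=0$ and $v_1^-=-v_2^-=v$. After a translation, $u$ is odd in $x$ by uniqueness. We combine Bogomolny's identity [20] with the monotonicity of the half-line momentum, which was also used in [11].

Let $h$ be the real-analytic square root of $2W$ that is positive on $(0,a_2)$. Let $E_+$ and $P_+$ be the integrals (3) over $x>0$, and put $\gamma=\gamma(v)$. Then

$$
\mathcal D:=\frac12\int_0^\infty\big[(u_t+vu_x)^2+(u_x/\gamma-h(u))^2\big]dx=E_+-vP_+-M_2/\gamma.
$$

Here $E_+$ is constant. For smooth solutions $\dot P_+=\frac12u_x(t,0)^2\ge0$, and the monotonicity passes to finite-energy solutions by approximation. So $\mathcal D$ does not increase. At $t=Cv^{-2}$, Theorem 2 gives $\mathcal D^{1/2}\lesssim v^{-1}e^{-\kappa/v}$, and this bound persists for all later times.

At any such time, let $\Psi(z)=u(t,z/\gamma)$ for $z\ge0$ and $\Psi=0$ for $z<0$. Then $\Psi'=h(\Psi)+\mathsf e$, with $\|\mathsf e\|_{L^2}\lesssim\mathcal D^{1/2}$. Translate $\Psi$ so that $\Psi(0)=H_2(0)$. The difference $\chi=\Psi-H_2$ satisfies

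$$
\chi(z)=\int_0^z\frac{H_2'(z)}{H_2'(z')}\big[\mathsf e(z')+O(\chi(z')^2)\big]dz'.
$$

By (4), the kernel is $O(e^{-m_{\min}|z-z'|})$. A continuity argument gives $\|\chi\|_\infty\lesssim\mathcal D^{1/2}$, and Young's inequality then gives $\|\chi\|_{H^1}\lesssim\mathcal D^{1/2}$. The first square in $\mathcal D$ controls $u_t$. By oddness, $u$ is within $O(\mathcal D^{1/2})$ of an outgoing pair on the whole line, and we have proved the following.

**Corollary 3.** *In the symmetric case, let $\kappa<\pi\omega_*/(2m_1)$. For small $v$ and every $t\ge Cv^{-2}$, the solution is within $e^{-\kappa/v}$, in the norm $\|\cdot\|_e$, of a symmetric pair of free kinks receding with speed exactly $v$. The positions of the pair are chosen depending on $t$.*

For the $\phi^6$ model, $W=u^2(1-u^2)^2$, we have $m_1=\sqrt2$ and $h=\sqrt2\,u(1-u^2)$. Here $L_2=\mathsf A^*\mathsf A$ with $\mathsf A=\partial_z-h'(H_2)$, and

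$$
\mathsf A\mathsf A^*=-\partial_z^2+(h'^2-hh'')(H_2)=-\partial_z^2+2+6H_2^4\ge2.
$$

This recovers the known absence of internal modes and gives $\omega_*=\sqrt2$. The defect is therefore at most

$$
\exp\Big[-\frac{\pi/2-o(1)}{v}\Big]
$$

for all $t\ge Cv^{-2}$. This replaces the bound $O(v^k)$ of [11].

## 5. Conclusions

A slow collision of $N$ repelling kinks, in any analytic potential with nondegenerate vacua, is described by a superposition of kinks whose centers follow the chain (7). The kinks deform during the encounter, but they recover their shapes up to an exponentially small defect. The rate is the product of two quantities that can be found without solving the field equation: the spectral gap of the static kinks and the half-width of the strip of analyticity of the particle motion.

The result has limits. It is an upper bound, and the defect vanishes for the sine-Gordon equation. We expect the rate $\omega_*\tau_*$ to be attained in generic two-kink collisions, but we have not proved this. Without symmetry, the estimate is proved up to the time $e^{\eta/\varepsilon}$, and for $N\ge3$ its constants depend on the offsets $c_j$. Kink–antikink collisions, in which attraction brings the cores together, are not covered.
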